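\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cG}{\mathcal G}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\bP}{\mathbb P}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\mov}{mov}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\newtheorem{propABC}[thmABC]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Very ampleness of adjoint bundles and the canonical slope}
\author{Claude}
\date{Autonomous unpublished manuscript}
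\maketitle

\begin{quotation}
\noindent\small{\bf Abstract} --- Let $A$ be an ample line bundle on a smooth complex projective variety $X$ of dimension $n\geq 3$, and let $\tau\geq 1$ be such that $\tau A-K_X$ is nef. We prove that $K_X+mA$ is very ample for $m\geq 8(n+1)^4\tau^{1-2/n}$.
\end{quotation}

\setcounter{tocdepth}{1}
{\scriptsize\tableofcontents}

\section{Introduction}

\subsection{Motivation}

This paper is about the very ampleness half of Fujita's conjecture \cite{Fuj87}. For an ample line bundle $A$ on a smooth projective variety $X$ of dimension $n$, the conjecture asserts that $K_X+mA$ is globally generated for $m\geq n+1$ and very ample for $m\geq n+2$.

Global generation is now well understood. Angehrn and Siu \cite{AS95} gave a quadratic bound, Han \cite{Han26} gave a linear one, and the preprint \cite{OAI26} reaches $n+1$. Distinct points are also separated under a quadratic bound \cite{AS95}. The difficulty lies with tangent vectors. Reider \cite{Rei88} settled the case of surfaces, but for $n\geq3$ no bound on $m$ in terms of $n$ alone is known to make $K_X+mA$ very ample. For threefolds, such a bound follows from a Bogomolov--Gieseker type inequality whenever that inequality holds \cite{BBMT14}.

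The unconditional theorems of Demailly \cite{Dem93,Dem96}, Siu \cite{Siu96} and Ein--Lazarsfeld--Nakamaye \cite{ELN96} use a second copy of $K_X$. Its cost is measured by the \textbf{canonical slope} of $(X,A)$, the least real number $\tau$ for which
\[
\tau A-K_X
\]
is nef. For $K_X+mA$ these theorems give bounds on $m$ that are linear in $\tau$. Fujita's conjecture predicts no dependence on $\tau$ at all.

\subsection{Very ampleness in terms of the canonical slope}

We lower the exponent of $\tau$ to $1-2/n$. This exponent vanishes for $n=2$, in agreement with Reider's theorem.

\begin{thmABC}[see Theorem~\ref{thm:veryample} and Proposition~\ref{prop:threefold}]
\label{thmA}
Let $X$ be a smooth projective variety of dimension $n\geq3$, let $A$ be an ample and $P$ a nef line bundle, and let $\tau\geq1$ be a real number such that $\tau A-K_X$ is nef.
\begin{enumerate}
\item The line bundle $K_X+mA+P$ is very ample for all
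\[
m\geq 8(n+1)^4\,\tau^{1-2/n}.
\]
\item If $n=3$, then $m\geq45(\tau+6)^{1/3}$ suffices.
\end{enumerate}
\end{thmABC}

\begin{rmk}
Theorem~\ref{thmA} falls short of Fujita's conjecture. We cannot remove the dependence on $\tau$, even for threefolds. The result is, however, out of reach of the usual criterion in terms of Seshadri constants. For the threefolds of \S\ref{sec:seshadri}, that criterion needs $m$ of order at least $\tau^{1/2}$.
\end{rmk}

The method applies to all finite subschemes, reduced or not.

\begin{thmABC}[see Theorem~\ref{thm:finite}]
\label{thmB}
In the situation of Theorem~\ref{thmA}, let $\ell\geq 1$ be an integer and enlarge $\tau$ so that $\tau\geq\sqrt\ell$. Then $K_X+mA+P$ separates every subscheme of length $\ell$ provided that
\[
m\geq\ell+4(2n)^n\,\ell^{1/n}\tau^{1-2/n}.
\]
\end{thmABC}

The coefficient $1$ of $\ell$ is optimal, as collinear points in $\bP^n$ show.

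\subsection{Base loci of dimension one}

The standard way to separate a finite scheme $Z$ is to construct a linear series that is very singular along $Z$ and has only isolated base points there. In the approach by differentiation, removing the base curves is the most expensive step. We keep these curves and bound their genus instead.

\begin{propABC}[see Proposition~\ref{prop:genus}]
\label{propC}
Let $\fa\subseteq\cO_X$ be an ideal whose zero locus has dimension at most one, and let $M$ be an ample line bundle such that $\fa\otimes M$ is globally generated. If a one-dimensional subscheme $W$ satisfies $\cJ(\fa^c)\subseteq\cI_W$ for a rational number $c>0$, then
\[
2p_a(W)-2\leq(K_X+2cM)\cdot W.
\]
\end{propABC}

Nadel vanishing bounds $p_a(W)-1$ by an expression that contains one copy of $K_X\cdot W$. Proposition~\ref{propC} bounds $2p_a(W)-2$ with the same single copy, which is what an embedding theorem for curves requires. There is no hypothesis on the singularities of $W$, and $W$ may be non-reduced.

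We prove Proposition~\ref{propC} in \S\ref{sec:genus} by pulling back along Frobenius. Genus inequalities of this shape for threefolds appear in \cite{BBMT14}, and the extraction of a top Chern character from Euler characteristics of iterated pullbacks is used for abelian threefolds in \cite{BMS16}. The linear series are constructed in \S\ref{sec:series} by the differentiation technique of \cite{ELN96}, which goes back to \cite{Dem93}. The passage from genus bounds to separation is due to Catanese, Franciosi, Hulek and Reid \cite{CFHR99}. Theorems~\ref{thmA} and \ref{thmB} are deduced in \S\ref{sec:effective}.

\section{Conventions and preliminaries}

\subsection{Conventions}

Throughout, $X$ is a smooth connected complex projective variety of dimension $n\geq3$, and $A$ is an ample line bundle on $X$. Line bundles are written additively. A line bundle $L$ \textbf{separates} a finite subscheme $Z$ if $H^0(X,L)\to H^0(Z,L|_Z)$ is surjective. Thus $L$ is very ample if and only if it separates all subschemes of length $2$.

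For a non-empty finite subscheme $Z$ of length $\ell$, let $e(Z)$ be the sum of the Hilbert--Samuel multiplicities of $\cI_Z$, so that
\[
\operatorname{length}(\cO_X/\cI_Z^r)=e(Z)\,r^n/n!+O(r^{n-1}).
\]
Lech's inequality \cite{Lec60} states that $e(Z)\leq n!\,\ell$. If $\ell=2$, then $Z$ is a local complete intersection and $e(Z)=2$.

For a one-dimensional closed subscheme $W$ we put $p_a(W)=1-\chi(\cO_W)$, and $L\cdot W$ denotes the degree of $L$ on the fundamental $1$-cycle $[W]$. Hence $\chi(\cO_W\otimes L)=\chi(\cO_W)+L\cdot W$.

\subsection{Multiplier ideals}
\label{sec:multiplier}

We use the following facts, in which $\fa$ and $\fb$ are non-zero ideals and $c>0$ is rational.
\begin{enumerate}
\item (Nadel vanishing, \cite[Corollary 9.4.15]{Laz04}.) If $\fa\otimes M$ is globally generated and $L-cM$ is ample, then $H^1(X,(K_X+L)\otimes\cJ(\fa^c))=0$.
\item (Skoda and Brian\c con--Skoda, \cite[\S9.6.C]{Laz04}.) We have $\cJ(\fb^n)\subseteq\fb$. For $r\geq n$, the integral closure of $\fb^r$ lies in $\fb^{r-n+1}$.
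\item (Reduction modulo $p$.) Choose a model of $X$, $\fa$ and $\cJ(\fa^c)$ over a finitely generated subring $R\subseteq\mathbb C$. Then for all closed points $s$ in a dense open subset of $\operatorname{Spec}R$, and all powers $q$ of the residue characteristic, we have
\begin{equation}
\label{eq:frobenius}
\fa_s^{\lceil cq\rceil}\subseteq\big(\cJ(\fa^c)_s\big)^{[q]}.
\end{equation}
\end{enumerate}
Here $\fb^{[q]}$ is the ideal generated by the $q$-th powers of local sections of $\fb$. For (3), Hara and Yoshida \cite[Theorem 6.8]{HY03} identify $\cJ(\fa^c)_s$ with the test ideal of $\fa_s^c$. By \cite[Definition 2.9 and Proposition 2.22]{BMS08}, the test ideal is the smallest ideal $\fb$ with $\fa_s^{\lceil cq\rceil}\subseteq\fb^{[q]}$ for all $q$.

\subsection{Revisiting the curve embedding theorem}

The next lemma is essentially contained in \cite{CFHR99}. We include the proof because our schemes may have embedded and isolated points.

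\begin{lem}
\label{lem:adjunction}
Let $Y\subseteq X$ be a closed subscheme of dimension at most one, let $Z\subseteq Y$ be a finite subscheme of length $\ell$, and let $Q$ be a line bundle. If $H^0(Y,Q|_Y)\to H^0(Z,Q|_Z)$ is not surjective, then there is a one-dimensional closed subscheme $W\subseteq Y$ with
\[
Q\cdot W\leq 2p_a(W)-2+\ell.
\]
\end{lem}

\begin{proof}
Let $\cI\subseteq\cO_Y$ be the ideal of $Z$. By assumption $H^1(Y,\cI\otimes Q)\neq0$. So $Y$ has dimension one, and there is a non-zero map $\cI\otimes Q\to\omega_Y$ to the dualizing sheaf. Let $\cG$ be its image. Since $\omega_Y$ represents the dual of $H^1$, it has no non-zero subsheaf of finite length, and neither does $\cG$.

Let $W\subseteq Y$ be defined by the annihilator of $\cG$. As $\cO_W$ embeds into $\mathcal End(\cG)$, the scheme $W$ is Cohen--Macaulay of pure dimension one. Moreover
\[
\cG\subseteq\mathcal Hom(\cO_W,\omega_Y)=\omega_W.
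\]
The two quotients $\cG$ and $\cI\cO_W\otimes Q$ of $\cI\otimes Q$ agree away from $Z$ and have no non-zero subsheaves of finite length, so they coincide. The sheaves $\cO_W$ and $\omega_W$ have the same length at each generic point of $W$. Hence $\omega_W/\cG$ has finite length. Since $\cI\cO_W$ has colength at most $\ell$ in $\cO_W$, we obtain
\[
\chi(\cO_W)+Q\cdot W-\ell\leq\chi(\cG)\leq\chi(\omega_W)=-\chi(\cO_W).\qedhere
\]
\end{proof}

\subsection{Differentiating sections}
\label{sec:diff}

Put $a=\binom{n+1}2+1$ and $B=K_X+aA$. The line bundle $B$ is globally generated by \cite{AS95}. It is ample because $K_X+(n+1)A$ is nef by the cone theorem. For any nef line bundle $P$, Kodaira vanishing shows that $K_X+(n+1)B+P$ is $0$-regular with respect to $B$. By \cite[Example 1.8.22]{Laz04} it follows that
\begin{equation}
\label{eq:linear}
K_X+(n+2)B+P\quad\text{is very ample.}
\end{equation}
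In particular $H=K_X+(n+2)B$ is very ample. For the rest of the paper we fix
\begin{equation}
\label{eq:G}
G=K_X+(n+1)H=(n+2)^2K_X+(n+1)(n+2)aA.
\end{equation}
By Kodaira vanishing, $H^1(X,G)=0$ and $G$ is $0$-regular with respect to $H$. So $G$ is globally generated. The bundle $T_X\otimes G=\Omega_X^{n-1}\otimes(n+1)H$ is globally generated as well, since $\Omega^{n-1}_{\bP}(n)$ is globally generated on the projective space $\bP$ into which $H$ embeds $X$.

\begin{lem}
\label{lem:diff}
Let $Q$ be a line bundle, $\fb$ an ideal, and $r\geq b\geq0$ integers. Suppose that $s\in H^0(X,Q\otimes\fb^r)$ has $\mult_y(s)\leq b$ at a point $y$. Then some section of $(Q+bG)\otimes\fb^{r-b}$ does not vanish at $y$.
\end{lem}

\begin{proof}
The sheaf of differential operators $Q\to Q+G$ of order at most one is an extension of $T_X\otimes G$ by $G$. By the properties of $G$ above, every element of the fibre of $T_X\otimes G$ at $y$ is the symbol of a global operator.

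If $\mult_y(s)>0$, choose such an operator $\partial$ whose symbol at $y$ does not annihilate the leading form of $s$. Then $\mult_y(\partial s)=\mult_y(s)-1$, and $\partial s$ is a section of $(Q+G)\otimes\fb^{r-1}$ by the Leibniz rule. If $\mult_y(s)=0$, multiply $s$ by a section of $G$ that does not vanish at $y$. Repeating this $b$ times proves the lemma.
\end{proof}

\section{Curves in multiplier subschemes}
\label{sec:genus}

In this section $\fa\subseteq\cO_X$ is an ideal whose zero scheme $V(\fa)$ has dimension at most one, $M$ is an ample line bundle such that $\fa\otimes M$ is globally generated, and $c>0$ is rational.

\subsection{The genus bound}

\begin{prop}
\label{prop:genus}
Let $W\subseteq X$ be a one-dimensional closed subscheme with $\cJ(\fa^c)\subseteq\cI_W$. Then
\[
2p_a(W)-2\leq(K_X+2cM)\cdot W.
\]
\end{prop}

\begin{proof}
\textit{Step 1: reduction to a finite field.} Spread out all the data over a finitely generated subring of $\mathbb C$. After localizing this ring we may assume that the model of $X$ is smooth and projective with geometrically connected fibres, and that the models of all subschemes involved are flat. We may also assume that \eqref{eq:frobenius} holds, and that on each fibre $M$ is ample and $\fa\otimes M$ is globally generated. By flatness, the dimension of $V(\fa)$ and the numbers $\chi(\cO_W)$, $K_X\cdot W$ and $M\cdot W$ are the same on all fibres.

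We pass to a closed fibre and keep the notation. Thus $X$ is now defined over a finite field $\mathbb F$, and for all powers $q$ of $\#\mathbb F$ we have
\begin{equation}
\label{eq:containment}
\fa^{\lceil cq\rceil}\subseteq\cI_W^{[q]}.
\end{equation}
Let $F\colon X\to X$ be the $q$-power Frobenius. It is a flat morphism over $\mathbb F$, and $F^*\cO_W=\cO_X/\cI_W^{[q]}$.

\smallskip
\textit{Step 2: a vanishing statement.} Choose $r_0$ such that $H^1(V(\fa),jM)=0$ for all $j\geq r_0$, and put $r=\lceil cq\rceil$. For $0\leq j<r$, the sheaf $(\fa^j/\fa^{j+1})\otimes jM$ is a globally generated $\cO_{V(\fa)}$-module. Hence $(\fa^j/\fa^{j+1})\otimes(r+r_0)M$ is a quotient of a direct sum of copies of $\cO_{V(\fa)}\otimes(r+r_0-j)M$.

The functor $H^1$ is right exact on sheaves supported in dimension at most one. So $H^1$ vanishes on each of these graded pieces, and therefore on $(\cO_X/\fa^r)\otimes(r+r_0)M$. By \eqref{eq:containment}, it also vanishes on the quotient $F^*\cO_W\otimes(r+r_0)M$. We conclude that
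\begin{equation}
\label{eq:chi}
\chi\big(X,F^*\cO_W\otimes(\lceil cq\rceil+r_0)M\big)\geq0,
\end{equation}
where $r_0$ does not depend on $q$.

\smallskip
\textit{Step 3: Riemann--Roch.} We have $\ch_i(\cO_W)=0$ for $i<n-1$ and $\ch_{n-1}(\cO_W)=[W]$. By Hirzebruch--Riemann--Roch,
\[
\gamma:=\deg\ch_n(\cO_W)=\chi(\cO_W)+\tfrac12K_X\cdot W.
\]
Frobenius raises line bundles to the $q$-th power. By the splitting principle it multiplies $\ch_i$ of a vector bundle by $q^i$. Since $F$ is flat, the same holds for coherent sheaves. A second application of Hirzebruch--Riemann--Roch turns \eqref{eq:chi} into
\[
q^n\gamma+q^{n-1}\Big((\lceil cq\rceil+r_0)M-\tfrac12K_X\Big)\cdot W\geq0.
\]
Dividing by $q^n$ and letting $q\to\infty$ gives $\gamma+cM\cdot W\geq0$. This is the assertion, because $2p_a(W)-2=-2\chi(\cO_W)$.
\end{proof}

\subsection{A separation criterion}

\begin{cor}
\label{cor:criterion}
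Let $Z$ be a finite subscheme of length $\ell$ with $\cJ(\fa^c)\subseteq\cI_Z$. Let $L$ be a line bundle such that $L-cM$ is ample and
\[
(L-2cM)\cdot C>\ell
\]
for every integral curve $C\subseteq V(\fa)$. Then $K_X+L$ separates $Z$.
\end{cor}

\begin{proof}
The scheme $Y$ defined by $\cJ(\fa^c)$ contains $Z$ and is supported in $V(\fa)$. By Nadel vanishing, every section of $(K_X+L)|_Y$ extends to $X$. If $K_X+L$ does not separate $Z$, then Lemma~\ref{lem:adjunction} and Proposition~\ref{prop:genus} give a one-dimensional subscheme $W\subseteq Y$ with
\[
(K_X+L)\cdot W\leq2p_a(W)-2+\ell\leq(K_X+2cM)\cdot W+\ell.
\]
The terms $K_X\cdot W$ cancel, leaving $(L-2cM)\cdot W\leq\ell$. This is impossible, since $[W]$ is a non-zero effective sum of integral curves in $V(\fa)$.
\end{proof}

\section{Linear series with base locus of dimension at most one}
\label{sec:series}

We fix a non-empty finite subscheme $Z\subseteq X$ and write $e=e(Z)$. Our aim is to construct an ideal to which Corollary~\ref{cor:criterion} applies.

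\subsection{Moving self-intersection numbers}

Let $U\subseteq H^0(X,L)$ be a non-zero subspace. Choose a log resolution $\pi\colon X'\to X$ of its base ideal, and write $\pi^*L=Q+E$, where $E$ is the fixed part and $Q$ is generated by $U$. The number
\[
\mov(U)=(Q^n)
\]
does not depend on the resolution.

If $Q_1$ and $Q_2$ are nef and $Q_2-Q_1$ is effective, then replacing a factor $Q_1$ by $Q_2$ does not decrease an intersection product of nef classes. In particular, $\mov(U)$ does not decrease when $U$ is enlarged.

\begin{lem}
\label{lem:upper}
Let $L$ be ample, and suppose that the base locus of $U\neq0$ has dimension $d$. Let $V$ be a $d$-dimensional component of it along which all sections in $U$ have multiplicity at least $r$. Then
\[
\mov(U)\leq(L^n)-r^{n-d}(L^d\cdot V).
\]
\end{lem}

\begin{proof}
Choose $\pi$ to be an isomorphism away from the base locus. General divisors $D_1,\dots,D_{n-d}$ in $|U|$ intersect properly, so their intersection is an effective $d$-cycle $\Gamma$. The coefficient of $V$ in $\Gamma$ is at least $r^{n-d}$. The part of $\Gamma$ that is not supported in the base locus represents $\pi_*(Q^{n-d})$. Therefore
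\[
(L^n)=(L^d\cdot\Gamma)\geq\big((\pi^*L)^d\cdot Q^{n-d}\big)+r^{n-d}(L^d\cdot V)\geq(Q^n)+r^{n-d}(L^d\cdot V).\qedhere
\]
\end{proof}

\begin{lem}
\label{lem:lower}
Let $L$ be an ample line bundle and $N$ a positive integer with $(L^n)>eN^n$. Then $U_k=H^0(X,kL\otimes\cI_Z^{kN})$ is non-zero for large $k$, and
\[
\limsup_{k\to\infty}\frac{\mov(U_k)}{k^n}\geq(L^n)-eN^n.
\]
\end{lem}

\begin{proof}
The first claim follows by comparing $h^0(X,kL)$ with the length of $\cO_X/\cI_Z^{kN}$.

Let $N'>N$ be rational with $(L^n)>e(N')^n$. Take a log resolution $\mu$ of $\cI_Z$, and let $E$ be the effective divisor cut out by the inverse image of $\cI_Z$. The same count shows that $\xi=\mu^*L-N'E$ has
\[
\vol(\xi)\geq(L^n)-e(N')^n>0.
\]
By Fujita's approximation theorem in the form \cite[Theorem 11.4.11]{Laz04}, $\vol(\xi)$ is the upper limit of $\mov(H^0(k\xi))/k^n$ over those $k$ for which $kN'$ is an integer. The sections of $k\xi$ are the sections of $kL$ that lie in the integral closure of $\cI_Z^{kN'}$. For large $k$ they belong to $U_k$, by Brian\c con--Skoda. Thus the upper limit in the statement is at least $(L^n)-e(N')^n$. Now let $N'\to N$.
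\end{proof}

\subsection{Cutting down the base locus}

\begin{prop}
\label{prop:cut}
Let $t$ and $\delta$ be positive rational numbers with
\begin{equation}
\label{eq:condition}
t^2\delta^{n-2}>e\,\big(n+(n-2)\delta\big)^n.
\end{equation}
Then there are an integer $k>0$ with $kt,k\delta\in\mathbb Z$ and an ideal $\fa\subseteq\cI_Z^{kn}$ such that $\dim V(\fa)\leq1$ and $\fa\otimes k\big(tA+(n-2)\delta G\big)$ is globally generated.
\end{prop}

\begin{proof}
For $0\leq j\leq n-2$, put
\[
L_j=tA+j\delta G,\qquad N_j=n+(n-2-j)\delta.
\]
Since $e\geq1$ and $N_0>\delta$, condition \eqref{eq:condition} forces $t>\delta$. Hence
\begin{equation}
\label{eq:alld}
t^d\delta^{n-d}>eN_j^n\qquad\text{for }2\leq d\leq n\text{ and all }j.
\end{equation}
As $G$ is nef, each $L_j$ is ample, and $(L_j^d\cdot V)\geq t^d$ for every subvariety $V$ of dimension $d$.

For $k$ with $kt,k\delta\in\mathbb Z$, consider
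\[
U_{j,k}=H^0\big(X,kL_j\otimes\cI_Z^{kN_j}\big).
\]
Taking powers of sections shows that the base locus of $U_{j,k}$ can only shrink when $k$ is replaced by a multiple. So there is an integer $k_0$ such that, for each $j$, this base locus is the same closed set $\Sigma_j$ for all multiples $k$ of $k_0$. From now on $k$ is such a multiple.

For $j<n-2$, Lemma~\ref{lem:diff} with $b=k\delta$ shows that
\begin{equation}
\label{eq:gap}
\mult_y(s)>k\delta\qquad\text{for all }s\in U_{j,k}\text{ and all }y\in\Sigma_{j+1}.
\end{equation}
In particular $\Sigma_{j+1}\subseteq\Sigma_j$.

We prove by induction that $\dim\Sigma_j\leq n-1-j$. The case $d=n$ of \eqref{eq:alld} gives $(L_j^n)>eN_j^n$. So Lemma~\ref{lem:lower} applies to $k_0L_j$ and $k_0N_j$ for every $j$. In particular $\Sigma_0\neq X$.

Now let $j<n-2$ and $d=n-1-j\geq2$, and assume that $\dim\Sigma_j\leq d$. Suppose that $\Sigma_{j+1}$ contains an irreducible variety $V$ of dimension $d$. Then $V$ is a component of $\Sigma_j$ of maximal dimension. By \eqref{eq:gap} and Lemma~\ref{lem:upper},
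\[
\frac{\mov(U_{j,k})}{k^n}\leq(L_j^n)-\delta^{n-d}t^d
\]
for all $k$. Comparing with Lemma~\ref{lem:lower} gives $\delta^{n-d}t^d\leq eN_j^n$, which contradicts \eqref{eq:alld}. This completes the induction.

Thus $\dim\Sigma_{n-2}\leq1$. Since $N_{n-2}=n$, the base ideal $\fa$ of $U_{n-2,k_0}$ has the required properties.
\end{proof}

\section{Effective very ampleness}
\label{sec:effective}

\subsection{Varieties of arbitrary dimension}

All our bounds come from the following statement.

\begin{prop}
\label{prop:main}
Let $Z\subseteq X$ be a subscheme of finite length $\ell\geq1$, let $P$ be a nef line bundle, and let $\sigma$ be a real number such that $\sigma A-G$ is nef. Suppose that positive real numbers $t,\delta$ and an integer $m$ satisfy
\[
t^2\delta^{n-2}>e(Z)\big(n+(n-2)\delta\big)^n\qquad\text{and}\qquad m>\ell+2t+2(n-2)\delta\sigma.
\]
Then $K_X+mA+P$ separates $Z$.
\end{prop}

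\begin{proof}
Both inequalities are strict, so we may assume that $t$ and $\delta$ are rational. Take $k$ and $\fa$ from Proposition~\ref{prop:cut}, and set
\[
M=k\big(tA+(n-2)\delta G\big),\qquad c=1/k,\qquad L=mA+P.
\]
By Skoda's theorem, $\cJ(\fa^c)\subseteq\cJ(\cI_Z^n)\subseteq\cI_Z$. Moreover
\[
L-2cM=\big(m-2t-2(n-2)\delta\sigma\big)A+2(n-2)\delta(\sigma A-G)+P.
\]
The coefficient of $A$ in the first summand exceeds $\ell$, and the other two summands are nef. So $L-2cM$ is ample and has degree greater than $\ell$ on every integral curve. Then $L-cM$ is ample too, and Corollary~\ref{cor:criterion} applies.
\end{proof}

\begin{thm}
\label{thm:veryample}
Let $\tau\geq1$ be such that $\tau A-K_X$ is nef, and let $P$ be a nef line bundle. Then $K_X+mA+P$ is very ample for $m\geq8(n+1)^4\tau^{1-2/n}$.
\end{thm}

\begin{proof}
Note that $a\leq n^2$. If $\tau\leq n^n$, then
\[
(n+2)(\tau+a)\leq2n^2(n+2)\,\tau^{1-2/n}\leq m.
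\]
So $mA-(n+2)B$ is nef, and we conclude by \eqref{eq:linear}.

Now let $\tau>n^n$. By \eqref{eq:G} we may take $\sigma=2(n+2)^2\tau$. Put
\[
\delta=2n\,\tau^{-2/n}<2/n,\qquad t=\delta\tau.
\]
Then $n+(n-2)\delta\leq n+2-4/n\leq4n/3$. Hence
\[
t^2\delta^{n-2}=(2n)^n>2\,(4n/3)^n\geq2\big(n+(n-2)\delta\big)^n.
\]
Furthermore,
\[
2+2t+2(n-2)\delta\sigma\leq\big(2+4n+8n(n-2)(n+2)^2\big)\tau^{1-2/n}<8(n+1)^4\tau^{1-2/n}.
\]
By Proposition~\ref{prop:main}, all subschemes of length $2$ are separated.
\end{proof}

Taking $P=\lceil\tau\rceil A-K_X$ gives an effective form of Matsusaka's theorem.

\begin{cor}
With $\tau$ as above, $mA$ is very ample for $m\geq\lceil\tau\rceil+8(n+1)^4\tau^{1-2/n}$. \qed
\end{cor}

The leading term cannot be improved. On a double cover of $\bP^n$ branched in degree $2d$, with $A$ the pullback of $\cO(1)$, we have $K_X=(d-n-1)A$, and $mA$ is very ample only for $m\geq d$.

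\begin{thm}
\label{thm:finite}
Let $\ell\geq1$, let $\tau\geq\sqrt\ell$ be such that $\tau A-K_X$ is nef, and let $P$ be a nef line bundle. Then $K_X+mA+P$ separates every subscheme of length $\ell$ for
\[
m\geq\ell+4(2n)^n\ell^{1/n}\tau^{1-2/n}.
\]
\end{thm}

\begin{proof}
We apply Proposition~\ref{prop:main} with
\[
\sigma=(n+2)^2(a+1)\tau,\qquad\delta=\ell^{1/n}\tau^{-2/n}\leq1,\qquad t=(2n)^n\delta\tau.
\]
For $Z$ of length $\ell$, Lech's inequality gives
\[
t^2\delta^{n-2}=(2n)^{2n}\ell>n!\,\ell\,(2n)^n\geq e(Z)\big(n+(n-2)\delta\big)^n.
\]
We also have
\[
2(n-2)\sigma/\tau=(n-2)(n+2)^2(n^2+n+4)<2(2n)^n.
\]
Indeed, the middle term is $400$ for $n=3$, is $1728$ for $n=4$, and is at most $8n^5$ for $n\geq5$. Hence $2t+2(n-2)\delta\sigma<4(2n)^n\delta\tau$, as required.
\end{proof}

\subsection{Threefolds}

\begin{prop}
\label{prop:threefold}
Let $n=3$, let $\tau\geq0$ be such that $\tau A-K_X$ is nef, and let $P$ be a nef line bundle. Then $K_X+mA+P$ is very ample for $m\geq45(\tau+6)^{1/3}$.
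\end{prop}

\begin{proof}
Here $a=7$ and $G=25K_X+140A$. Put $u=(\tau+6)^{1/3}$, so that $u^2>3.3$. We choose
\[
\sigma=25u^3,\qquad t=14u,\qquad\delta=0.31\,u^{-2}<0.1.
\]
Then
\[
t^2\delta=60.76>2\cdot3.1^3>2(3+\delta)^3\qquad\text{and}\qquad 2+2t+2\delta\sigma=2+43.5\,u<45u.
\]
So Proposition~\ref{prop:main} applies to all subschemes of length $2$.
\end{proof}

\subsection{Comparison with Seshadri constants}
\label{sec:seshadri}

The Seshadri criterion \cite[Theorem 5.1.17]{Laz04} yields $1$-jets of $K_X+mA$ at a point $x$ when $m\,\varepsilon(A;x)>n+1$. The following variant of Miranda's examples \cite[Example 5.2.1]{Laz04} shows that this criterion cannot prove Proposition~\ref{prop:threefold}.

For $r\geq3$, let $f(x_0,x_1)$ be a binary form of degree $r(r+1)$ that has simple zeros and is divisible by $x_0$. Consider
\[
S=\{z^r=y^{r+1}+f(x_0,x_1)\}\subseteq\bP(1,1,r,r+1),
\]
with coordinates $x_0,x_1,y,z$. This surface is quasi-smooth and avoids the two singular points of the ambient space. So $S$ is smooth, $\cO_S(1)$ is an ample line bundle of self-intersection $1$, and $K_S=\cO_S(r^2-r-3)$. The curve $\{x_0=0\}$ has degree $1$ and has multiplicity $r$ at $[0:1:0:0]$.

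On $X=S\times\bP^1$ with $A=\cO_S(1)\boxtimes\cO(1)$, we may therefore take $\tau=r^2$, and there are points with $\varepsilon(A;x)\leq1/r$. At these points the Seshadri criterion requires $m>4r$. Proposition~\ref{prop:threefold} gives very ampleness already for $m\geq45(r^2+6)^{1/3}$.

\end{document}
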